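# SPARSE DATA AND JACOBI ENSEMBLES: LARGEST CANONICAL CORRELATION, TRACY–WIDOM LIMITS AND RAMANUJAN GRAPHS

Claude

*Autonomous unpublished manuscript*

Two data sets, with $p$ and $q$ variables on $n$ cases, are held fixed, and the cases of one are put in random order. Suppose that $p$ and $q$ grow in proportion to $n$, and that within each set the cases have essentially equal leverage. We prove that the largest canonical correlation obeys the Tracy–Widom law, with the centering and scaling of the Gaussian theory. No delocalization is assumed, so the data may be categorical and extremely sparse. One special case is the Tracy–Widom limit for random regular graphs of fixed degree, due to Huang, McKenzie and Yau. Others give the limit for sparse contingency tables and for biregular graphs, at least 66% of which are asymptotically Ramanujan at both edges. The proof reveals the permutation one pair at a time and uses only low moments of the resulting Schur complements.

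**1. Introduction.** For two independent Gaussian samples, the squared canonical correlations form a Jacobi orthogonal ensemble. Johnstone (2008) showed that the largest is approximated by the Tracy–Widom law $F_1$, and so supplied critical values for Roy's test. A user of these values must ask how much of the Gaussian model is needed.

The limit survives when the data matrices have independent non-Gaussian entries [Han, Pan and Yang (2018), Yang (2022)]. Such data still resemble Gaussian data, in that all off-diagonal entries of their hat matrices are small. One of the oldest uses of canonical correlation, the scoring of categories in a two-way table, lies at the other extreme. With a few cases per category, each row of the hat matrix is concentrated on a bounded number of entries.

We therefore fix the data and study the permutation distribution. The main result is that equality of leverages, a condition which can be read from the data, is enough.

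The results are stated below and discussed in Section 2. Section 3 introduces a Markov chain of matrices and outlines the proof. Section 4 estimates one step of the chain, and Sections 5 and 6 follow it over long times. Section 7 contains a Gaussian comparison, and Section 8 completes the argument.

1.1. *Statement of results.* Let $P$ and $Q$ be the orthogonal projections onto the spans of the mean-centered columns of the two data matrices. They are deterministic real $n\times n$ projections of ranks $p$ and $q$, with $P\mathbf 1=Q\mathbf 1=0$. Let $\Pi$ be a uniformly random permutation matrix. The canonical correlations $r_1\ge r_2\ge\cdots$ are the singular values of $P\Pi Q$. Assume that, as $n\to\infty$,

$$\liminf\frac{\min(p,q)}{n}>0,\qquad \limsup\frac{p+q}{n}<1,\tag{1}$$

$$\sum_a(P_{aa}-p/n)^2+\sum_a(Q_{aa}-q/n)^2=O(1).\tag{2}$$

Put $N=n-1$, $\sin^2(\gamma/2)=p/N$, $\sin^2(\varphi/2)=q/N$ and

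$$\mu_\pm=\sin^2\Big(\frac{\varphi\pm\gamma}{2}\Big),\qquad \sigma_\pm^3=\frac{\sin^4(\varphi\pm\gamma)}{4N^2\sin\varphi\sin\gamma}.$$

THEOREM 1. *Under (1) and (2), $(r_1^2-\mu_+)/\sigma_+\Rightarrow F_1$.*

If also $\liminf(q-p)/n>0$, then $(\mu_--r_p^2)/\sigma_-\Rightarrow F_1$. To see this, apply the theorem with $Q$ replaced by its complement in $\mathbf 1^\perp$.

1.2. *Categorical data.* Fix integers $d_1\ge d_2\ge2$ with $d_1\ge3$, and let $n$ run through their common multiples. Consider an $(n/d_1)\times(n/d_2)$ table with row sums $d_1$ and column sums $d_2$. Let $s_2$ and $s_{\min}$ be its second largest and smallest singular values. Take $p=n/d_1-1$ and $q=n/d_2-1$.

THEOREM 2. *Draw the table either from the permutation distribution, or uniformly from the tables with entries $0$ and $1$. Then*

$$\frac{s_2^2-(\sqrt{d_1-1}+\sqrt{d_2-1})^2}{d_1d_2\sigma_+}\Rightarrow F_1,\qquad \frac{(\sqrt{d_1-1}-\sqrt{d_2-1})^2-s_{\min}^2}{d_1d_2\sigma_-}\Rightarrow F_1,$$

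*the second provided $d_1>d_2$. When $d_2=2$, the same holds for a uniform $0$–$1$ table with distinct columns.*

**2. Related statistical settings and implications.**

2.1. *Three settings.*

*Exchangeable samples.* Suppose two random samples are independent, one has exchangeable rows, (1) holds, and (2) holds in probability. Conditioning on the data gives the limit $F_1$ for the usual statistic, whatever the dependence among variables within a sample. Gaussian samples qualify, since their leverages have variance $O(1/n)$.

*One-way layout with small groups.* Let $n$ units with responses satisfying (2) be assigned at random to groups of equal size $d\ge2$. Then $r_1^2$ is Roy's greatest root, and Theorem 1 gives its limiting randomization distribution under (1).

*Ramanujan graphs.* A $0$–$1$ table is a simple biregular graph. Since $F_1(0)=0.83\ldots$, a limiting proportion $F_1(0)$ of these graphs satisfy $s_2\le\sqrt{d_1-1}+\sqrt{d_2-1}$. Asymptotically at least $2F_1(0)-1>0.66$ of them also satisfy $s_{\min}\ge\sqrt{d_1-1}-\sqrt{d_2-1}$. With $d_2=2$ and distinct columns, the table is the incidence matrix of a uniform simple $d_1$-regular graph, whose eigenvalues are the numbers $s_j^2-d_1$.

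2.2. *Discussion.*

*Related work.* Miller, Novikoff and Sabelli (2008) conjectured the limit $F_1$ for regular and bipartite regular graphs. Huang, McKenzie and Yau (2024) proved it for regular graphs, together with optimal rigidity and independence of the two edges. We recover their marginal laws by a different argument. For biregular graphs, Brito, Dumitriu and Harris (2022) located the edges up to $o(1)$. Marcus, Spielman and Srivastava (2015) constructed infinite families obeying the upper Ramanujan bound. I am not aware of an earlier proof of the limits in Theorem 2 for $d_2\ge3$. Bulk statistics of regular graphs are treated in OpenAI (2026).

*Scope.* Condition (2) cannot simply be dropped. If both classifications have a positive fraction of singleton categories, then $r_1=1$ with probability tending to one. Unlike Johnstone (2008), we obtain no rate of convergence.

**3. Strategy of proof.**

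3.1. *Revealing the permutation.* Take two copies of $\{1,\dots,n\}$, called sides $1$ and $2$. At each step choose labels $k$ on side $1$ and $k'$ on side $2$, independently and uniformly from those still *open*, and declare $\Pi e_{k'}=e_k$. Time $\ell$ runs down from $N$ to $0$, with $\ell+1$ labels open on each side.

Let $V_\ell$ be the $2\ell$-dimensional space of vectors supported on open labels and summing to zero on each side. Let $I_1,I_2$ project onto its two sides, and write $\bar\imath=3-i$. For an open label $a$, let $u_a$ be the normalized projection of $e_a$ on $V_\ell$. Put

$$u=u_k,\qquad u'=u_{k'},\qquad E=(u,u'),\qquad J=\begin{pmatrix}0&1\\1&0\end{pmatrix}.$$

Let $\mathbb E$ average over the next pair, and $\mathbb E'$ over $k'$ alone. The vectors $u,u'$ are independent, and

$$\mathbb Eu=\mathbb Eu'=0,\qquad \mathbb Euu^T=I_1/\ell,\qquad \mathbb Eu'u'^T=I_2/\ell.\tag{3}$$

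The space $V_{\ell-1}$ is the complement of $u,u'$ in $V_\ell$. A surviving $u_a$ becomes $(1-\ell^{-2})^{-1/2}(u_a+u_{(a)}/\ell)$, where $u_{(a)}$ is whichever of $u,u'$ lies on the side of $a$. Since $\Pi u'=u$, the unrevealed part of $\Pi$ is represented by the involution $\mathcal J_\ell=\sum_{j\le\ell}E_jJE_j^T$ of $V_\ell$.

3.2. *A chain of Schur complements.* Fix $w_1,w_2>1$ and $g,s>0$, and put $z=w_1+w_2-1/g$. On the vectors $f\in V_N$ with $u^Tf=u'^Tf$ for every revealed pair, define

$$\mathcal H_\ell(f)=w_1|I_1f|^2+w_2|I_2f|^2+\tfrac z2|f-I_1f-I_2f|^2-f^T(P\oplus Q)f.$$

The form $\mathcal H_0$ is that of $z-P-\Pi Q\Pi^T$, so $\mathcal H_0\succ0$ exactly when $r_1<z-1$. Let $G_\ell$ be the compression of $\mathcal H_\ell^{-1}$ to $V_\ell$, and set

$$X=X_\ell=\Sigma(G_\ell/g-I)\Sigma,\qquad \Sigma=sI_1+s^{-1}I_2.$$

LEMMA 1. *Suppose $\mathcal H_\ell\succ0$.*

(a) *If $\det(J-E^TXE)<0$, then $\mathcal H_{\ell-1}\succ0$, and $X_{\ell-1}$ is the compression to $V_{\ell-1}$ of*
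$$X+\Delta,\qquad \Delta=XE\Theta E^TX,\qquad\Theta=(J-E^TXE)^{-1}.\tag{4}$$

(b) *$\mathcal H_0\succ0$ if and only if $\mathcal J_\ell-X$ has signature $(\ell,\ell)$.*

PROOF. Congruence by $\Sigma$ preserves $J$, so take $s=1$. Let $E$ contain the next $j$ pairs, let $J$ exchange the members of each pair, and put $J_\pm=(I\pm J)/2$. Then $\mathcal H_{\ell-j}$ is the increasing limit, as $\kappa\to\infty$, of $\mathcal H_\ell+E(\kappa J_--J_+/2g)E^T$. By additivity of inertia under Schur complements, the latter is positive definite exactly when $2gJ_+-J_-/\kappa-E^TG_\ell E$ has $j$ positive eigenvalues. This matrix increases to $g(J-E^TXE)$, which is negative on the range of $J_-$. Take $j=\ell$ for (b). For (a), take $j=1$ and use Woodbury's formula. □

We also run (4) from other symmetric matrices. Call $X$ *bounded below* if $X+b_1I_1+b_2I_2\succ0$ for positive constants with $b_1b_2\le1$. A step as in (a) preserves this property, with the same $b_i$. Indeed, subtracting $E\{J+\operatorname{diag}(b_1,b_2)\}E^T$ creates at most one nonpositive eigenvalue. The block $E^TXE-J$ accounts for it, so its Schur complement is positive.

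3.3. *Two runs.* With $y=p/N$ and $\zeta=w-1+y$, we have on $\mathbf 1^\perp$

$$(w-P)^{-1}=g_P(w)\{I+(P-y)/\zeta\},\qquad 1/g_P(w)=\zeta+1-2y-y(1-y)/\zeta.$$

Put $\hat P=(P-y)/\sqrt{y(1-y)}$, so that $\hat P^2=I+2\hat P\cot\gamma$. Define $g_Q,\hat Q$ likewise. Choose

$$s^2=\tan\frac{\pi+\gamma-\varphi}{4},\qquad\zeta_1=\tfrac12s^2\sin\gamma,\qquad\zeta_2=\tfrac12s^{-2}\sin\varphi.$$

Since $\varphi+\gamma<\pi$, both $w_i$ exceed $1$. Substitution gives

$$g_P(w_1)=g_Q(w_2)=g_*:=\frac{\cos\frac12(\varphi-\gamma)}{\cos\frac12(\varphi+\gamma)},\qquad s^2+s^{-2}=\frac2{\cos\frac12(\varphi-\gamma)}.$$

With $g=g_*$ we get $z=z_*:=1+\sqrt{\mu_+}$ and $X_N=\hat P\oplus\hat Q$. The cube of this matrix has trace $\tau N$, where $\tau=2(\cot\gamma+\cot\varphi)>0$.

Fix $x_0\in\mathbb R$. The *main run* keeps these $w_i$ and takes $g=g_*/(1+\delta_0)$, so that $X_N=(1+\delta_0)(\hat P\oplus\hat Q)+\delta_0\Sigma^2$. Choose $\delta_0=O(N^{-2/3})$ so that $\operatorname{tr}X_N=-x_0(\tau N)^{1/3}$. Then

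$$(z-1)^2=\mu_++x_0\sigma_++O(N^{-4/3}).$$

Thus Theorem 1 amounts to $\mathbb P\{\mathcal H_0\succ0\}\to F_1(x_0)$.

The *remote run* takes $1/g=1/g_*+\beta N^{-1/3}$, with $\beta$ a large constant, and $g_P(w_1)=g_Q(w_2)=g$. Its initial matrix is $\xi_1\hat P\oplus\xi_2\hat Q$, with $1-\xi_i\asymp\beta N^{-1/3}$. At $g_*$ the derivatives of $w_1,w_2$ in $1/g$ are $(1+s^{\mp4})^{-1}$. They sum to one and are strictly increasing, so $z-z_*\asymp\beta^2N^{-2/3}$. Hence $w_1,w_2,z$ all exceed their values in the main run. While both forms are positive, it follows that

$$G_\ell^{\rm main}\succeq G_\ell^{\rm remote}.\tag{5}$$

3.4. *Outline.* The moments (3) are those of vectors uniform on spheres. As a result, $\operatorname{tr}X$, $\operatorname{tr}X^2-2\ell$ and $\operatorname{tr}X^3$ are nearly conserved in the main run down to $\ell_0=\lceil LN^{2/3}\rceil$, for $L$ large. By (5), $X_{\ell_0}$ is close to a matrix of bounded rank. The rest of the permutation acts on that matrix as a GOE matrix, and the three traces determine the limiting probability.

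*Relation to other work.* Following a resolvent along a martingale is the method of characteristics [e.g., von Soosten and Warzel (2019)]. Henheik and Knowles (2026) develop a flow method for Erdős–Rényi graphs. A real spectral parameter is also used in the barrier method of Batson, Spielman and Srivastava (2012). Section 7 adapts the interpolation idea of Lee and Schnelli (2015) and Fan and Johnstone (2022).

**4. One step of the chain.**

4.1. *Preliminaries.* We write $\|\cdot\|$, $\|\cdot\|_1$, $\|\cdot\|_2$ for the operator, trace and Hilbert–Schmidt norms. The increment from $\ell$ to $\ell-1$ is $\delta$, and $\operatorname{av}$ averages over open labels. Put

$$x_a=Xu_a,\qquad X_{ab}=u_a^TXu_b,\qquad d_a=X_{aa},\qquad\rho_a=|x_a|^2.$$

For $a=k$ write $x,d,\rho$, and for $a=k'$ write $x',d',\rho'$. Let $\xi=X_{kk'}$ and $\omega=\min(1,|\xi|+|dd'|)$. We follow the traces

$$h_i=\operatorname{tr}I_iX,\quad T_{ij}=\ell^{-1}\operatorname{tr}I_iXI_jX,\quad t_i=T_{i1}+T_{i2},\quad m=\ell^{-2}\operatorname{tr}X^4,$$

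with $h=\max|h_i|$ and $t=\max t_i$. We also follow

$$D=\ell\operatorname{av}d_a^2,\quad R=\operatorname{av}\rho_a^2,\quad S=\operatorname{av}(\rho_a-1)^2,\quad\Lambda=\operatorname{av}|x_a|_4^4,$$

where $|f|_4^4=\frac{\ell}{\ell+1}\sum_b(u_b^Tf)^4\le|f|^4$.

Set $A=1+D+R$ and $B=D+\sqrt R$. Constants $C$ never depend on $X$. **In this section, $f\lesssim g$ and $f=O(g)$ mean $|f|\le CA^Cg$.** From the definitions and (3),

$$\max|d_a|\lesssim1,\quad\max\rho_a\lesssim\ell^{1/2},\quad\|X\|^2/\ell\le\sqrt m\le2t,\quad t^2\le2R,\quad h^2\le2\ell D,\quad\Lambda\le R,$$

$$\mathbb E'\xi^2\le\rho/\ell,\qquad\mathbb E'\omega^2\lesssim\ell^{-1/2},\qquad\mathbb E\omega^2\le Ct/\ell+O(\ell^{-2}).$$

By (1) we may fix constants with $\tan(\gamma/2)\tan(\varphi/2)<\vartheta_0<\vartheta<1$. A step is *regular* if $|\xi|\le\vartheta$ and $|dd'|\le(1-\vartheta)^2/2$. The determinant in Lemma 1(a) is then negative, and

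$$\Theta=\frac1{(1-\xi)^2-dd'}\begin{pmatrix}d'&1-\xi\\1-\xi&d\end{pmatrix}.$$

By Markov's inequality,

$$\mathbb P\{\text{irregular step}\}\le C(\Lambda/\ell+D^2/\ell^2).\tag{6}$$

At an irregular step we put $\Theta=0$ and then kill the chain. In all cases,

$$|\Theta_{12}-1|\le C\omega,\quad|\Theta_{12}-1-\xi|\le C(\xi^2+|dd'|),\quad|\Theta_{11}-d'|\le C\omega|d'|.\tag{7}$$

Let $(v,v')=XE\Theta$. At a regular step $E^T(v,v')=J\Theta-I$, so $|u^Tv|\le C\omega$ and $|u'^Tv|\le C|d'|$. Here and below, estimates also hold with the sides exchanged.

The new matrix has the same nonzero eigenvalues as $X+Z$, where $Z=\Delta-(X+\Delta)EE^T$ has rank at most two. Put

$$\Delta_0=xx'^T+x'x^T,\quad Z_0=\Delta_0-XEE^T,\quad M=h_2I_1+h_1I_2+I_1XI_2+I_2XI_1.$$

LEMMA 2. *We have $\mathbb E\Delta_0=0$ and $\|\mathbb E\Delta-\ell^{-2}XMX\|_1\lesssim\ell^{-1}$. Moreover*

$$\mathbb E\|Z\|^4\lesssim1,\qquad\mathbb E\|\Delta E\|^2\lesssim\ell^{-1},\qquad\mathbb E\|\Delta E\|^4\lesssim R\ell^{-1/2},$$
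$$\mathbb E\|\Delta-\Delta_0\|^2+\mathbb E\|Z-Z_0\|(\|Z\|+\|Z_0\|)\lesssim\ell^{-1/2}.$$

PROOF. By (3), the matrix $(1+\xi)\Delta_0+d'xx^T+dx'x'^T$ has mean $\ell^{-2}XMX$. By (7), its distance from $\Delta$ is at most a constant times

$$(\xi^2+|dd'|)\sqrt{\rho\rho'}+\omega(|d'|\rho+|d|\rho').$$

This has mean $O(1/\ell)$, because $\mathbb E\xi^2\rho\le2R/\ell$ and $\mathbb E'|\xi d'|\lesssim\sqrt\rho/\ell$. The other bounds follow by independence and Cauchy–Schwarz from

$$\|\Delta-\Delta_0\|\le C(\omega\sqrt{\rho\rho'}+|d'|\rho+|d|\rho'),\qquad|\Delta u|\le C(|d||x'|+\omega|x|).$$

The highest moments needed are $\mathbb E\xi^2\rho^2\lesssim R\ell^{-1/2}$ and $\mathbb Ed'^4\,\mathbb E\rho^4\lesssim\ell^{-1}\cdot\ell$. □

4.2. *Traces.* Put $\nu=1+\|X\|$ and $\mathcal R=\nu\ell^{-1/2}+(h+\nu)m+m^{1/2}$.

LEMMA 3. (a) *We have*
$$\mathbb E\delta h_i=\ell^{-2}\operatorname{tr}I_iXMX-h_i/\ell+O(\ell^{-1}),\qquad\mathbb E(\delta h_i)^2\le Cm+O(\ell^{-1}).$$

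(b) *Let $F,F'$ be bounded linear combinations of $I_1,I_2$. Up to $O(\ell^{-1/2})$, the increment of $\operatorname{tr}FXF'X$ has mean*
$$-\frac2\ell\operatorname{tr}FXF'X+\frac2{\ell^2}\operatorname{tr}FXF'XMX+\frac1{\ell^2}\sum_i\big\{\operatorname{tr}(FXI_iX)\operatorname{tr}(F'XI_{\bar\imath}X)+\operatorname{tr}FXI_iXF'XI_{\bar\imath}X\big\}.$$
*Its second moment is at most $C\ell^{-2}\|XFXF'X\|_2^2+O(1)$.*

(c) *We have*
$$\mathbb E\delta\operatorname{tr}X^3=\frac3\ell\sum_i(t_{\bar\imath}-1)\operatorname{tr}I_iX^3+O(\mathcal R),$$
$$\mathbb E\delta\operatorname{tr}X^4=\frac4\ell\sum_i(t_{\bar\imath}-1)\operatorname{tr}I_iX^4+\frac4{\ell^2}\operatorname{tr}(I_1X^3)\operatorname{tr}(I_2X^3)+O(\nu\mathcal R+1).$$
*Also $\mathbb E|\operatorname{tr}Z^3|\lesssim\mathcal R$ and $\mathbb E(\delta\operatorname{tr}X^3-\operatorname{tr}Z^3)^2\lesssim\nu^4(m+1/\ell)+\nu^2$.*

PROOF. The $I_i$ commute with $EE^T$, so each new trace is obtained by replacing $X$ with $X+Z$.

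Lemma 2 gives the means of the terms linear in $Z$. The part $\Delta EE^T$ contributes at most $C|d|\omega$ in (a). It contributes at most $C\nu^{j-2}\|XE\|\|\Delta E\|$ to a trace of degree $j\ge2$.

For second moments use $\mathbb E(u^THu')^2\le\|H\|_2^2/\ell^2$ and $\mathbb Ed'^2\rho^2\lesssim1/\ell$. These give the bounds in (a) and (b), and

$$\mathbb E(\operatorname{tr}X^jZ)^2\lesssim\nu^{2j}(m+1/\ell)+\nu^{2j-2},\qquad j=1,2.$$

In the quadratic terms, replace $Z$ by $Z_0$ using Lemma 2. They become sums of products of two entries of the matrices $E^TX^jE$, with $F,F'$ inserted in (b). Entries of $E^TXE$ have $L^2$ norm $O(\ell^{-1/2})$. For $j\ge2$, diagonal entries have $L^2$ norm $O(\nu^{j-2})$, and off-diagonal entries have $L^2$ norm at most $\nu^{j-2}m^{1/2}$.

In (b), discard the products containing an entry of $E^TXE$ and evaluate the rest by (3). In (c), discard also those containing an off-diagonal entry. The displayed terms remain, together with multiples of $\mathbb E\rho^2$ and $\mathbb E\rho'^2$ in degree four.

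Finally, since $Z$ has rank at most two, $Z^3=(\operatorname{tr}Z)Z^2-cZ$ with $|c|\le\|Z\|^2$. Hence

$$|\operatorname{tr}Z^3|\le C|\operatorname{tr}Z|\|Z\|^2,\qquad|\operatorname{tr}XZ^3|\le C(\nu|\operatorname{tr}Z|+|\operatorname{tr}XZ|)\|Z\|^2.$$

Cauchy–Schwarz and $\mathbb E\|Z\|^4\lesssim1$ complete the proof. □

4.3. *Rows and entries.* For $f\in V_\ell$ put $\alpha=u^Tf$ and $\alpha'=u'^Tf$. Let $\mathcal Af$ be the projection of $f+\alpha v+\alpha'v'$ on $V_{\ell-1}$. Then $X_{\ell-1}=\mathcal AX$ on $V_{\ell-1}$. Write $\iota=Cm^{1/4}(\sqrt t+h/\sqrt\ell)$.

LEMMA 4. *There is $\Gamma\ge0$, with $\Gamma\lesssim S+\ell^{-1/2}$ and $\Gamma\le\frac54+O(R)$, such that for every unit $f$ the variable $j=|\mathcal Af|^2-1$ satisfies*

$$\ell\,\mathbb Ej\le t-1+\iota+O(\ell^{-1/4}),\qquad\ell\,\mathbb Ej^2\le\Gamma|f|_4^4+\iota+O(\ell^{-1/2}).$$

PROOF. With $\psi=|v|^2-1$ and $\psi'=|v'|^2-1$,

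$$j=\{\alpha^2\psi+\alpha'^2\psi'\}+2\alpha\alpha'v^Tv'+2f^T(\alpha v+\alpha'v')+j_*,$$

where

$$|j_*|\le C\{\alpha^2(\omega+d'^2)+\alpha'^2(\omega+d^2)+|\alpha\alpha'|(|d|+|d'|)\}.$$

Thus $\mathbb E|j_*|\lesssim\ell^{-5/4}$ and $\mathbb Ej_*^2\lesssim\ell^{-3/2}$.

By (7), $||v|^2-\rho'|\le C(\omega\rho'+|d'|\sqrt{\rho\rho'}+d'^2\rho)$. Also $\max\rho_a^2\le2+C\ell S$. Uniformly in $k$, therefore,

$$\mathbb E'|v|^2=t_2+O(\ell^{-1/4}),\qquad\mathbb E'\psi^2\lesssim S+\ell^{-1/2},\qquad\mathbb E'|v|^4\lesssim R.$$

This gives the mean of the term in braces. Next, $|\mathbb E\alpha\alpha'x^Tx'|\le\sqrt m/\ell$, and $v^Tv'-x^Tx'$ has $L^2$ norm $O(\ell^{-1/4})$. In $\mathbb E\alpha f^Tv$ the leading term has mean zero. The term $d'\alpha f^Tx$ has mean at most $h\|X\|/\ell^2$, and by (7) the rest contributes at most $Cm^{1/4}\sqrt t/\ell+O(\ell^{-5/4})$. The first bound follows.

For the second, use $(a+b)^2\le\frac54a^2+5b^2$, with $a$ the term in braces. We have

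$$\psi\psi'\le1+\psi_+\psi'_+,\qquad(v^Tv')^2\le(1+\psi_+)(1+\psi'_+),$$
$$2\alpha^2\alpha'^2\psi_+\psi'_+\le\alpha^4\psi_+^2+\alpha'^4\psi_+'^2.$$

Further, $\mathbb E\alpha^2\alpha'^2(1+\psi_+)\lesssim\ell^{-3/2}$ and $\mathbb E\alpha^2(f^Tv)^2\le C\sqrt m/\ell+O(\ell^{-3/2})$. So take for $\Gamma$ the maximum, over $k$ and both sides, of $\mathbb E'(\frac54\psi^2+C\psi_+^2)$. □

LEMMA 5.

$$\ell\,\mathbb E\delta R\le(2t-2+3\iota)R+\Gamma\Lambda+O(B^2\ell^{-1/8}),\tag{8}$$
$$\ell\,\mathbb E\delta D\le(-\tfrac34+C\Lambda)D+CR(1+t+h^2/\ell)+O(B\ell^{-1/4}),\tag{9}$$
$$\ell\,\mathbb E\delta\Lambda\le-\Lambda+O(\Lambda^2+\ell^{-1/8}).\tag{10}$$

PROOF. We apply the update formulas to all open labels, including $k,k'$, and then subtract the terms for $k,k'$. Factors $1+O(\ell^{-2})$ are immaterial.

The new row $a$ is $\mathcal A(x_a+x_{(a)}/\ell)$. Lemma 4 bounds $\operatorname{av}\mathbb E|\mathcal Ax_a|^4$. Also

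$$\mathbb E|\mathcal Ax-x|^4+\operatorname{av}\mathbb E|\mathcal Ax_a-x_a|^4\lesssim B^2\ell^{-1/2}.$$

By Hölder's inequality and $\mathbb Ex=0$, the summand $x_{(a)}/\ell$ changes the mean by $O(B^2\ell^{-9/8})$. The two subtracted terms have total mean $2R+O(B^2\ell^{-1/8})$, which cancels the change in the number of labels. This proves (8).

The new entries are $X_{ab}+\epsilon_{ab}=(u_a+u_{(a)}/\ell)^T(X+\Delta)(u_b+u_{(b)}/\ell)$. On the diagonal, (3) and (7) give $|\epsilon_{kk}|\le C|d|(\omega+1/\ell)$ and

$$|\mathbb E\epsilon_{aa}|\le C\rho_a\ell^{-3/2}(\sqrt t+h/\sqrt\ell)+O\big(\ell^{-7/4}(\rho_a+\rho_a^{1/2}+B^{1/2})\big),$$
$$\operatorname{av}\mathbb E\epsilon_{aa}^2\le C(R+D\Lambda)\ell^{-2}+O(B\ell^{-3}).$$

Hence

$$\ell\,\mathbb E\delta D\le-D+C\{R+D\Lambda+\sqrt{DR}\,(\sqrt t+h/\sqrt\ell)\}+O(B\ell^{-1/4}),$$

which implies (9).

For general $a,b$, with $\bar\rho_a=1+\rho_a$, the same relations give

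$$|\mathbb E\epsilon_{ab}|\lesssim\ell^{-3/2}\sqrt{\bar\rho_a\bar\rho_b},\qquad\mathbb E\epsilon_{ab}^2\lesssim\ell^{-2}\bar\rho_a\bar\rho_b,\qquad\sum_{a,b}\mathbb E\epsilon_{ab}^4\lesssim\Lambda^2+\ell^{-1}.\tag{11}$$

Sum $(X_{ab}+\epsilon_{ab})^4\le X_{ab}^4+4X_{ab}^3\epsilon_{ab}+C(X_{ab}^2\epsilon_{ab}^2+\epsilon_{ab}^4)$. By Hölder's inequality, the two middle terms contribute $O(\ell^{-1/4})$. By the bound on $\mathbb E\|\Delta E\|^4$, deleting the rows and columns $k,k'$ removes $4\Lambda+O(\ell^{-1/8})$ on average. Since $\sum X_{ab}^4=2(\ell+1)^2\Lambda/\ell$, we obtain (10). □

**5. From time $N$ to time $LN^{2/3}$.** We repeatedly use a form of Gronwall's inequality. Let $Y_\ell\ge0$ be adapted, and set it to zero after killing. Suppose that before killing $\ell\,\mathbb E\delta Y\le(a_\ell-a)Y+b_\ell$, with deterministic $a,a_\ell,b_\ell\ge0$ and $\sum a_\ell/\ell\le C$. Then the mean of $Y_\ell$ is at most

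$$C\Big\{(\ell/\ell_1)^aY_{\ell_1}+\sum_{\ell<j\le\ell_1}(\ell/j)^ab_j/j\Big\}.\tag{12}$$

By the supermartingale inequality, $Y$ exceeds $y$ on $[\ell,2\ell]$ with probability at most $C/y$ times (12). Such probabilities will be summed over dyadic blocks.

Put $\lambda=\ell/N^{2/3}\le N^{1/3}$, and fix a sufficiently small $\varepsilon>0$.

PROPOSITION 1. *Let $\eta>0$, and let $L$ and then $N$ be large. For either run, the following hold with probability at least $1-\eta$. All steps down to $\ell_0$ are regular, $\Lambda\le N^{-1/20}$ at time $\ell_0$, and for $\ell\ge\ell_0$,*

$$A\le\lambda^\varepsilon,\qquad h\le CN^{1/3},\qquad t\le1+C\lambda^{-5/4},\qquad m\le\lambda^{-11/4}.$$

*In the main run, $|t_i-1|\le C\lambda^{-5/4}$ and*

$$|N^{-1/3}\operatorname{tr}X+x_0\tau^{1/3}|+|N^{-1}\operatorname{tr}X^3-\tau|\le C\lambda^{-1/4}.$$

*In the remote run, $t\le C(\lambda/\beta+1/\lambda)$. Neither $C$ nor $L$ depends on $\beta$.*

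PROOF. Initially $D=O(1)$ and $S=o(1)$ by (2). Also $X_N$ is bounded below with $b_1b_2<1$, since $\hat P\succeq-\tan(\gamma/2)$ and $\hat Q\succeq-\tan(\varphi/2)$.

*Step 1: traces.* Put $e_i=\ell(t_i-1)$. Define accumulated errors $\mathcal M_j$, starting at zero, by

$$\delta\mathbf h=\frac{TJ-I}{\ell}\mathbf h+\delta\mathcal M_1,\qquad\delta\mathbf e=\frac{TJ-I}{\ell}\mathbf e+\delta\mathcal M_2,$$
$$\delta\operatorname{tr}X^3=\frac3\ell\sum_i(t_{\bar\imath}-1)\operatorname{tr}I_iX^3+\delta\mathcal M_3.$$

Kill the chain if $|\mathcal M_j|>N^{j/3}\lambda^{-1/4}$ or $m>\lambda^{-11/4}$. Steps 2 and 3 add killing rules which ensure $A\le\lambda^\varepsilon$.

The matrix $I+(TJ-I)/\ell$ has nonnegative entries and row sums $1+(t_i-1)/\ell$. Apply it to $\mathbf e-\mathcal M_2$ and $\mathbf h-\mathcal M_1$. By induction, before killing,

$$e_i\le CN^{2/3}\lambda^{-1/4},\qquad h\le CN^{1/3}.$$

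The first bound is two-sided in the main run. In the remote run, $|e_i|\le C\beta N^{2/3}$. Since $\operatorname{tr}I_iX^3\ge-C\ell$, the third equation gives $|\operatorname{tr}I_iX^3|\le CN$. Summing the equations now gives the assertions on $\operatorname{tr}X$ and $\operatorname{tr}X^3$.

For the remote run, let a bar denote the average of the two components. Then $\delta(\bar e-\bar{\mathcal M}_2)=e_1e_2/\ell^2\le\bar e^2/\ell^2$. So $y=1-N^{-2/3}(\bar e-\bar{\mathcal M}_2)$ satisfies $\delta y\ge-y^2N^{2/3}/\ell^2$, and starts above $\beta/C$. Hence $1/y\le C/\beta+(1+o(1))/\lambda$, which gives the bound on $t$.

It remains to bound the probability of killing. Before killing, $\nu\le2N^{1/3}\lambda^{-3/16}$ and $\mathcal R\le CN^{1/3}\lambda^{-27/16}$. By Lemma 3, $N^{-j/3}\delta\mathcal M_j$ is the sum of two terms:

- one with mean absolute value at most $CN^{-2/3}\lambda^{-3/2+C\varepsilon}$;
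- a martingale difference with variance at most $CN^{-2/3}\lambda^{-2+C\varepsilon}$.

Lemma 3(c) and (12) bound the mean of $\operatorname{tr}X^4$ by $CN^{4/3}\lambda^{-7/8+C\varepsilon}$, whereas its threshold is $N^{4/3}\lambda^{-3/4}$. By the Markov and Doob inequalities, these rules kill with probability at most $CL^{-1/10}$.

*Step 2: the range $\ell\ge N/L$.* Here short cycles occur and entries of order one persist. Kill if $A>K$, a large constant. By Step 1, $t_i=1+o(1)$ and $\iota=o(1)$, so $S=R-1+o(1)$. Inequality (8) becomes $\ell\,\mathbb E\delta R\le C_K(S+o(1))$. Hence $\sup S\to0$ in probability, and we may also kill when $S$ exceeds a sequence tending slowly to zero.

Fix an even $j\ge4$. Let $\phi$ be smooth, even, nondecreasing in $|x|$, equal to $x^j$ on $[-3,3]$ and constant for $|x|\ge4$. Let $f_{ii'}=\ell^{-1}\sum\phi(X_{ab})$, summed over $a$ on side $i$ and $b$ on side $i'$. We claim that

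$$\ell\,\mathbb E\delta f=fJf-f+o(1),\qquad\mathbb E|\delta f|^2=o(1/\ell).\tag{13}$$

Use $\phi(x+y)=\phi(x)+\phi(y)+\phi'(x)y+O(|x|y^2)$ and $|\phi'(x)|\le C|x|^{3/2}$. By (11), the last two terms contribute $O(\ell^{-1/4})$ to the sum over $a,b$.

By Lemma 2 we may replace $\epsilon_{ab}$ by $X_{ak}X_{bk'}+X_{ak'}X_{bk}$ in $\sum\mathbb E\phi(\epsilon_{ab})$. The event $\max(\rho,\rho')>2$ contributes $O(S)$. Off this event, the two products may be separated at a cost $C\mathbb E\sum_aX_{ak}^2|X_{ak'}|=o(1)$, and $\phi$ is multiplicative on each. This yields $fJf$. Deleting $k,k'$ and renormalizing yields $-f$.

The only part of $\delta\sum\phi(X_{ab})$ whose second moment may exceed $O(\ell^{1/2})$ is linear in $\Delta_0$. It has the form $u^TXHXu'$ with $\|H\|_2^2=O(\ell)$, and so has second moment $O(\ell m)=o(\ell)$. This proves (13).

Solving the limiting differential equation, with $\theta=\ell/N$,

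$$f=\theta f_0\{I-(1-\theta)Jf_0\}^{-1}+o(1)\tag{14}$$

uniformly, in probability. For $a\ne b$, $P_{ab}^2$ is at most $P_{aa}P_{bb}$ and at most $(1-P_{aa})(1-P_{bb})$. By (2), only boundedly many leverages differ from their mean by any fixed amount. So, up to $o(1)$, the initial matrix $f_0$ is diagonal, with entries at most $1$ whose product is at most $\vartheta_0^{j-2}$.

With $j=4$, (14) and $S=o(1)$ give $\Lambda\le C\theta+o(1)$, and we kill if this fails. For general $j$, the sum over steps of $\mathbb P\{|\xi|>\vartheta\}$ is at most $C\vartheta_0^{j-2}\vartheta^{-j}+o(1)$. Since $j$ is arbitrary, irregular steps have total probability $o(1)$.

Finally, (9) and (12) bound the mean of $D$ by a constant independent of $K$ and $L$. Thus killing by $A>K$ is unlikely for large $K$.

*Step 3: the range $\ell_0\le\ell\le N/L$.* Put $w=\min(N/\ell,\lambda)$, so that $L\le w\le N^{1/6}$. Kill if $A>w^\varepsilon$ or $\Lambda>w^{-1/4}$. Lemma 5 gives

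$$\ell\,\mathbb E\delta\Lambda\le-\tfrac34\Lambda+\ell^{-1/9},\qquad\ell\,\mathbb E\delta R\le w^{-1/5},\qquad\ell\,\mathbb E\delta D\le-\tfrac12D+CR.$$

By (12), $R$ and $D$ have bounded means, and $\Lambda$ has mean at most $C(\ell/N)^{3/4}+C\ell^{-1/9}$. Together with (6), this bounds the killing probability by $CL^{-\varepsilon}+o(1)$. It also gives the bound on $\Lambda$ at $\ell_0$. □

**6. Small initial matrices and the shape of $X_{\ell_0}$.**

6.1. *Subcritical chains.* For a chain started from $X$ at time $\ell_0$, define uncompressed matrices on $V_{\ell_0}$ by

$$\mathcal G_{\ell_0}=X,\qquad\delta\mathcal G=\mathcal GE\Theta E^T\mathcal G.$$

The compression of $\mathcal G_\ell$ to $V_\ell$ is $X_\ell$. While the steps are regular,

$$\mathcal G_\ell=X\{I-(\mathcal J_{\ell_0}-\mathcal J_\ell)X\}^{-1}.\tag{15}$$

PROPOSITION 2. *For every small $\eta>0$ there is $\eta_0>0$ with the following property. Let $\ell_0\to\infty$, let $X$ be bounded below, and suppose*

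$$t\le\eta_0,\qquad-K\le h_i/\sqrt{\ell_0}\le1,\qquad A\le K,\qquad\Lambda\to0.$$

*There is $K'=K'(K,\eta)$ such that, for each sufficiently small fixed $\epsilon$, the following hold with probability at least $1-\eta-o(1)$. Here $\ell_1=\lceil\epsilon\ell_0\rceil$.*

(a) *For $\ell\ge\ell_1$: $t\le\eta\ell/\ell_0$, $h\le K'\ell/\sqrt{\ell_0}$, $A\le K'$ and $\|\mathcal G_\ell\|_2^2\le K'\ell_0$.*

(b) *All steps are regular, and $\|\mathcal G_0-\mathcal G_{\ell_1}\|_2^2\le K'\epsilon\ell_0$.*

PROOF. *Times $\ell\ge\ell_1$.* Put $\mathsf t=\ell_0\ell^{-2}\operatorname{tr}X^2$ and $\mathsf h_i=\sqrt{\ell_0}\,h_i/\ell$. Kill when $\mathsf t>\eta$, when $\mathsf h_i\notin[-2K-2,2]$, or when $A>K'$. By (10) and (6), with probability $1-o(1)$, $\Lambda$ stays $o(1)$ and no irregular step occurs.

In Lemma 3(b), a negative $h_i$ multiplies $\operatorname{tr}I_{\bar\imath}X^3\ge-C\ell$. Hence $\ell_0\mathbb E\delta\mathsf t\le C\mathsf t+o(1)$, and $\mathsf t$ reaches $\eta$ with probability at most $C\eta_0/\eta+o(1)$.

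By Lemma 3(a), $\delta\mathsf h$ equals $TJ\mathsf h/\ell$ plus errors with total drift at most $C\eta^{3/2}+o(1)$ and total variance at most $C\eta^2+o(1)$. The matrix $TJ$ has nonnegative entries, and $\sum t/\ell\le\eta$. So $\mathsf h$ leaves its range with probability at most $C\eta^2+o(1)$.

Now $t+\iota\le C_K\ell/\ell_0$. By (8), (9) and (12), $R+D$ has mean at most $C_K(\ell/\ell_0)^{3/4}+o(1)$. This gives the bound on $A$.

*Times $\ell\le\ell_1$.* Fix a small $\zeta$. For small $\epsilon$, we have $R+D\le\zeta^3$ at time $\ell_1$ with probability near one. Put $b=\zeta(\ell/\ell_1)^{1/4}$, and kill if $D>b$ or $R>b^2$. Using $\Lambda\le R$ and $\Gamma\le\frac54+CR$ in Lemma 5,

$$\ell\,\mathbb E\delta R\le-\tfrac58R+Cb^2\ell^{-1/8},\qquad\ell\,\mathbb E\delta D\le-\tfrac58D+Cb^2+Cb\ell^{-1/4}.$$

By (12) and (6), killing before a large fixed time $\ell_*$ has probability at most $C(\zeta+\ell_*^{-1/8})$. At $\ell_*$ we have $\|X\|=o(1)$, so the remaining steps are regular.

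*The matrices $\mathcal G$.* The columns of $(I_1+I_2)\mathcal G$ evolve by $\mathcal A$. By Lemma 4, $y=\ell^{-1}\|(I_1+I_2)\mathcal G\|_2^2$ satisfies

$$\ell\,\mathbb E\delta y\le C_K(t+\iota+\ell^{-1/4})y.$$

So $\sup y$ is bounded in probability, uniformly in $\epsilon$. The increment $\delta\mathcal G$ consists of the centered term $\mathcal GEJE^T\mathcal G$, whose second moment is at most $4y^2$, and a remainder whose mean norm is at most $CAy\ell^{-1/2}$ by (7). Summation gives both bounds on $\mathcal G$. □

6.2. *Compactness and balance.* In the main run let $Y=X/\sqrt{2\ell}$, with eigenvalues $\mu_a$ and positive and negative parts $Y_\pm$. Put $\varsigma=I_1-I_2$ and $\mathcal K=Y_+^{1/2}\varsigma Y_+^{1/2}$.

PROPOSITION 3. *Let $L$ be large. At time $\ell_0$, on the event of Proposition 1:*

(a) *$\sum_{\mu_a\le\theta}\mu_a^2\to0$ in probability, as $N\to\infty$ and then $\theta\downarrow0$;*

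(b) *$\|\mathcal K\|_2\to0$ in probability as $N\to\infty$.*

PROOF. (a) Fix $L_1>L$ and $\eta>0$. Apply Proposition 1 to the remote run down to $\lambda=L'\gg L_1$, with $\beta\gg L'$, and continue with Proposition 2. With probability at least $1-2\eta-o(1)$, the remote matrix $X^r$ has $t\le\eta$ and $h=O(\sqrt\ell)$ for all $L\le\lambda\le L_1$.

By (5), $X-cX^r+(1-c)\Sigma^2\succeq0$, where $c=1-O(N^{-1/3})$ is the ratio of the two values of $g$. Hence $Y$ is the sum of a positive matrix of bounded trace and a matrix of Hilbert–Schmidt norm at most $\sqrt\eta+o(1)$. The Hoffman–Wielandt inequality gives (a). We also get $\|Y_-\|_2\to0$ in probability, uniformly on $L\le\lambda\le L_1$.

(b) On this range, kill also when $\|Y_-\|_2$ exceeds a sequence tending slowly to zero. Put $\Phi=\operatorname{tr}\varsigma Y\varsigma Y=\|\mathcal K\|_2^2+o(1)$ and $\chi=\operatorname{tr}\varsigma Y^2$. Substitute $I_i=(I\pm\varsigma)/2$ in Lemma 3(b). Then

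$$\ell\,\mathbb E\delta\Phi=-\Phi-\Phi^2+\chi^2+\mathsf r,\qquad\ell\,\mathbb E\delta\chi=\chi(\operatorname{tr}Y^2-1-\Phi)+\mathsf r'.$$

Up to $o(1)$, the remainders are sums of traces of products of three or four factors, each equal to $Y_+$ or $\mathcal K$. The products of three carry coefficients $O(h/\sqrt\ell)$. Every product in $\mathsf r$ contains $\mathcal K$ at least twice, and every product in $\mathsf r'$ at least once. Since $\|\mathcal K\|\le\|Y\|\le\lambda^{-11/16}$,

$$|\mathsf r|\le C\lambda^{-1}\|\mathcal K\|_2^2+o(1),\qquad|\mathsf r'|\le C\lambda^{-1}\|\mathcal K\|_2+o(1).$$

Likewise $\ell\,\mathbb E(\delta\chi)^2\le C\|Y\|^4\|\mathcal K\|_2^2+o(1)$. Therefore

$$\ell\,\mathbb E\delta\Phi\le-\tfrac12\Phi+\chi^2+o(1),\qquad\ell\,\mathbb E\delta(\chi^2)\le C\lambda^{-1}(\chi^2+\Phi)+o(1).$$

By Lemma 2 the largest jump of $\Phi$ is $o(1)$ in mean, so (12) applies to $\Phi$ up to $o(1)$.

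Let $\bar\chi$ be the largest mean of $\chi^2$ on the range. The first inequality bounds the mean of $\Phi$ by $C\{(\lambda/L_1)^{1/2}+\bar\chi\}+o(1)$. At $\lambda=L_1$ we have $|\chi|\le CL_1^{-5/4}$. The second inequality then gives

$$\bar\chi\le CL_1^{-1/2}+C\bar\chi/L+o(1).$$

Take $L>2C$, and let $N$ and then $L_1$ tend to infinity. □

**7. A Gaussian comparison.** Let $W$ be a GOE matrix with off-diagonal variance one. We use two known facts in dimension $j\to\infty$.

- $j^{1/6}\{\lambda_{\max}(W)-2\sqrt j\}\Rightarrow F_1$ [Tracy and Widom (1996)].
- At $2+ij^{-2/3}$, the empirical Stieltjes transform of $W/\sqrt j$ differs from that of the semicircle law by $O(j^{-1/3})$ in probability [Bourgade, Mody and Pain (2022), Theorem 1.1].

LEMMA 6. *Let $Y$ be a sequence of positive definite diagonal matrices, and put $p_j=\operatorname{tr}Y^j$. If $p_3\to0$, $p_4\le p_3^{3/2}$ and $p_2-1=o(p_3^{2/3})$, then*

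$$p_3^{-1/3}\{\lambda_{\max}(W-Y^{-1})-\operatorname{tr}Y\}\Rightarrow F_1.$$

PROOF. Put $\kappa=p_3^{-1/3}$. For fixed real $x$, put $z=\operatorname{tr}Y+x/\kappa$ and $G=(z+Y^{-1}-W)^{-1}$. Call a scalar *admissible* if it has the form

$$\phi=f\big((\operatorname{tr}G-z)/\kappa,\ \operatorname{tr}G^2/\kappa^2,\ \dots,\ \operatorname{tr}G^r/\kappa^r\big)\,1\{G\succ0\},\qquad f\in C_c^\infty.$$

It is smooth in $W$, with gradient $\nabla\phi=\sum_jjf_jG^{j+1}/\kappa^j$ on $\{G\succ0\}$. In this proof $\mathbb E$ averages over $W$. Integration by parts in $Y^{-1}G^j=G^{j-1}+(W-z)G^j$ gives

$$\mathbb E\phi G^j=Y\,\mathbb E\Big[\phi G^{j-1}+\phi(\operatorname{tr}G-z)G^j+\phi\sum_{i=2}^j(\operatorname{tr}G^i)G^{j+1-i}+j\phi G^{j+1}+2(\nabla\phi)G^j\Big].$$

The right side again involves only powers of $G$ with admissible coefficients. Iterating,

$$\mathbb E\nabla\phi=\sum_{j=2}^{18}c_jY^j+Y^{18}H,\qquad|c_j|\le C\kappa^{j-1},\qquad\|H\|\le C\kappa^{19}.$$

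The first two iterations show that $c_2=\mathbb E[\operatorname{tr}\nabla\phi+\kappa^{-1}f_11\{G\succ0\}]$ exactly.

Now vary the diagonal matrix $Y$, keeping $\kappa$ and $x$ fixed. The term $c_2\operatorname{tr}\dot Y$ cancels the effect of $\dot z$. Thus

$$\frac{d}{d\theta}\mathbb E\phi=\sum_{j=3}^{18}c_j\operatorname{tr}\dot YY^{j-2}+\operatorname{tr}\dot YY^{16}H.\tag{16}$$

Let $n_1=\lceil p_3^{-2}\rceil$ and $n_2=\lceil p_3^{-1}\rceil$. For $0<\theta<1$ use the path

$$a\sqrt{1-\theta}\,Y\ \oplus\ a\sqrt{\theta/n_1}\,\mathrm{Id}_{n_1}\ \oplus\ b\,\mathrm{Id}_{n_2},$$

where $n_2b^3=p_3\{1-(1-\theta)^{3/2}-\theta^{3/2}\}$ and $a^2=1-n_2b^2$. Note that $n_2b^2\to0$.

Along the path, the traces of the square and the cube have total variation $o(\kappa^{-2})$ and $o(\kappa^{-3})$. For $j\ge5$,

$$\int\operatorname{tr}|\dot Y|Y^{j-2}\,d\theta\le Cp_3^{3(j-1)/8}=C\kappa^{-9(j-1)/8}.$$

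Hence (16) integrates to $o(1)$. At the ends of the path, the vanishing diagonal entries drop out by bounded convergence. So $\mathbb E\phi$ differs by $o(1)$ from its value at $Y=n_1^{-1/2}\mathrm{Id}_{n_1}$, the undeformed GOE.

For the GOE, the two quoted facts show that $G\succ0$ and the first two arguments of $f$ are bounded, with probability arbitrarily near one when $x$ and the bound are large. By the comparison, the same holds for $Y$. On this event $(\operatorname{tr}G^r)^{1/r}/\kappa\to\|G\|/\kappa$ uniformly as $r\to\infty$. The variable in the lemma equals $x-\kappa/\|G\|$, so it has the same limit as for the GOE. □

**8. Proofs of Theorems 1 and 2.**

8.1. *The last $LN^{2/3}$ steps.* Fix $\eta>0$. The parameters are chosen in the order $L,c,\epsilon,\theta$, and then $N\to\infty$. Condition on the main run down to $\ell_0$. Outside an event of probability $2\eta$, we may treat $X=X_{\ell_0}$ and $Y=X/\sqrt{2\ell_0}$ as deterministic sequences having the properties in Propositions 1 and 3.

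*A shift.* Put $X^c=X(I+cY)^{-1}$. By Proposition 3(a), we can fix $c\ge2$ so that $X^c$ has $t\le\eta_0/2$. The matrix $X-X^c$ is positive semidefinite, with entries at most $Cc\sqrt{\rho_a\rho_b/\ell_0}$ in absolute value. Operator monotonicity and $b_1b_2<1$ show that $X^c$ is bounded below. So Proposition 2 applies to the chain $\mathcal G$ started from $X^c$.

If all its steps are regular, additivity of inertia shows that $\mathcal J_{\ell_0}-X^c$ has signature $(\ell_0,\ell_0)$. As $c'$ decreases from $c$ to $0$, the matrix $\mathcal J_{\ell_0}-X^{c'}$ decreases. By (15), it is singular exactly when $\sqrt{2\ell_0}/(c-c')$ is an eigenvalue of $\mathcal G_0$. Lemma 1(b) therefore gives

$$\mathcal H_0\succ0\iff\lambda_{\max}(\mathcal G_0)/\sqrt{2\ell_0}<1/c.\tag{17}$$

By Proposition 2(b), replacing $\mathcal G_0$ by $\mathcal G_{\ell_1}$ changes the normalized eigenvalue arbitrarily little when $\epsilon$ is small.

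*Reduction to bounded rank.* Let $Y_\theta$ be the diagonal matrix of the eigenvalues of $Y$ above $\theta$, and let $U$ hold the corresponding eigenvectors. Their number is bounded, and

$$|U^Tu_a|^2\le\rho_a/(2\ell_0\theta^2).\tag{18}$$

Put

$$\hat X=\sqrt{2\ell_0}\,U(Y_\theta^{-1}+c)^{-1}U^T+\Omega,\qquad\Omega=o_1I_1+o_2I_2.$$

The scalars $o_i=O(\ell_0^{-1/2})$ are chosen so that $\hat X$ and $X^c$ have the same $h_i$. By (18), Proposition 2 applies to $\hat X$, with $K$ depending on $\theta$. By Proposition 3(a), $\limsup\|X^c-\hat X\|_2^2/\ell_0\to0$ as $\theta\to0$.

Run both chains with the same pairs down to $\ell_1$, and put

$$\Psi=\|\mathcal G-\hat{\mathcal G}\|_2^2+|\mathbf h-\hat{\mathbf h}|^2.$$

Kill if a bound in Proposition 2(a) fails, or if $\Psi>\ell_0$.

For either chain, $R^*=\operatorname{av}|\mathcal Gu_a|^4$ stays bounded in probability. Indeed, by (3) and (7), the increment $\zeta_a$ of $\mathcal Gu_a$ satisfies

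$$|\mathbb E\zeta_a|\le K_1\bar\rho_a^{1/2}/\ell,\qquad\mathbb E|\zeta_a|^2\le K_1\bar\rho_a/\ell,\qquad\operatorname{av}\mathbb E|\zeta_a|^4\le K_1R^*/\ell.$$

These give $\ell\,\mathbb E\delta R^*\le K_2(1+R^*)$.

After killing when $R^*$ is large, the proof of Lemma 2 applies with $|\mathcal Gu_a|^2$ in place of $\rho_a$. It gives

$$\delta\mathcal G=\mathcal GEJE^T\mathcal G+\ell^{-2}\mathcal GM\mathcal G,\qquad\delta h_i=\operatorname{tr}I_i\Delta_0+\ell^{-2}\operatorname{tr}I_iXMX-h_i/\ell,$$

up to remainders with mean $O(\ell^{-1})$ and second moment $O(\ell^{-1/2})$.

The first term in each equation is centered, and its difference between the chains has second moment at most $K_3\Psi/\ell$. The other terms differ by at most $K_3\Psi^{1/2}/\ell$. Here $K_3$ depends only on bounds for $\|\mathcal G\|_2/\sqrt\ell$ and $h/\sqrt\ell$. Because $\Psi\le\ell_0$, it does not depend on $\theta$. Thus

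$$\mathbb E\delta\Psi\le CK_3\Psi/\ell+o(1).$$

For small $\theta$, therefore, $\|\mathcal G_{\ell_1}-\hat{\mathcal G}_{\ell_1}\|/\sqrt{\ell_0}$ is as small as we wish, outside an event of probability $C\eta$.

*The bounded-rank chain.* Put $\mathcal J=\mathcal J_{\ell_0}-\mathcal J_{\ell_1}$. By (15) and Woodbury's formula,

$$\hat{\mathcal G}_{\ell_1}/\sqrt{2\ell_0}=U\big\{Y_\theta^{-1}+c-\sqrt{2\ell_0}\,U^T(\mathcal J+\mathcal J\Omega\mathcal J)U\big\}^{-1}U^T+o(1)$$

in operator norm, provided the inverse is bounded.

Proposition 3(b) gives $U^TI_iU=\frac12I+o(1)$ at time $\ell_0$. By (18) and Chebyshev's inequality for sampling without replacement, $U^TI_iU=(\ell/2\ell_0)I+o(1)$ in mean square at later times.

The sum $\sqrt{2\ell_0}\,U^T\mathcal JU$ is a martingale. Its conditional covariances follow from (3), and (18) supplies Lyapunov's condition. So it is asymptotically $\sqrt{1-\epsilon}\,W$. Similarly, $\sqrt{2\ell_0}\,U^T\mathcal J\Omega\mathcal JU$ is asymptotically the scalar

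$$(1-\epsilon)\sqrt{\ell_0/2}\,(o_1+o_2)=(1-\epsilon)(\operatorname{tr}Y-\operatorname{tr}Y_\theta)+O\Big(c\sum_{\mu_a\le\theta}\mu_a^2\Big).$$

Put $\tilde Y=\sqrt{1-\epsilon}\,Y_\theta$ and

$$\Xi=\sqrt{1-\epsilon}\,\{\lambda_{\max}(W-\tilde Y^{-1})-\operatorname{tr}\tilde Y\}+(1-\epsilon)\operatorname{tr}Y.$$

On $\{\Xi<1\}$, the normalized eigenvalue in (17) is thus approximated in law by $1/(c-\Xi)$.

8.2. *Summing up.*

THEOREM 1. Let $p_3=\tau(2L)^{-3/2}$. For small $\epsilon$ and $\theta$, Propositions 1 and 3 give

$$\operatorname{tr}\tilde Y^2=1+O(L^{-5/4}),\qquad\operatorname{tr}\tilde Y^3=p_3\{1+O(L^{-1/4})\},\qquad\operatorname{tr}\tilde Y^4\le L^{-11/4},$$

and $\operatorname{tr}Y=p_3^{1/3}\{-x_0+O(L^{-1/4})\}$.

The hypotheses of Lemma 6 hold as $L\to\infty$. For large $L$, the distribution function of $p_3^{-1/3}\Xi+x_0$ is therefore within $\eta$ of $F_1$. By (17) and continuity of $F_1$, the conditional probability that $\mathcal H_0\succ0$ is within $C\eta$ of $F_1(x_0)$. Since $\eta$ is arbitrary, Theorem 1 follows. □

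The proof shows more. The conditional probability given the pairs revealed by time $\lceil n^{3/4}\rceil$ tends to $F_1(x_0)$ in probability.

THEOREM 2. Let $P$ and $Q$ project onto the centered indicators of classes of sizes $d_1$ and $d_2$. The sums in (2) vanish. The numbers $\sqrt{d_1d_2}\,r_j$ are the nontrivial singular values of the table, and

$$d_1d_2\mu_\pm=(\sqrt{d_1-1}\pm\sqrt{d_2-1})^2+O(1/n).$$

This proves the result for the permutation distribution.

The other two distributions arise by conditioning the associated bipartite multigraph to have no cycle of length two, or none of length two or four. These events have probability bounded below, by the classical Poisson limit for short cycles [Bollobás (1980), Wormald (1999)].

The expected number of such cycles is bounded. By symmetry, the last $\lceil n^{3/4}\rceil+1$ pairs lie on one with probability $O(n^{-1/4})$. So each conditioning event agrees, up to probability $o(1)$, with an event determined at time $\lceil n^{3/4}\rceil$. The preceding remark completes the proof. □

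## REFERENCES

Batson, J., Spielman, D. A. and Srivastava, N. (2012). Twice-Ramanujan sparsifiers. *SIAM J. Comput.* **41**.

Bollobás, B. (1980). A probabilistic proof of an asymptotic formula for the number of labelled regular graphs. *European J. Combin.* **1**.

Bourgade, P., Mody, K. and Pain, M. (2022). Optimal local law and central limit theorem for β-ensembles. *Comm. Math. Phys.* **390**.

Brito, G., Dumitriu, I. and Harris, K. D. (2022). Spectral gap in random bipartite biregular graphs and applications. *Combin. Probab. Comput.* **31**.

Fan, Z. and Johnstone, I. M. (2022). Tracy–Widom at each edge of real covariance and MANOVA estimators. *Ann. Appl. Probab.* **32**.

Han, X., Pan, G. and Yang, Q. (2018). A unified matrix model including both CCA and F matrices in multivariate analysis: The largest eigenvalue and its applications. *Bernoulli* **24**.

Henheik, J. and Knowles, A. (2026). Bernoulli flow for Erdős–Rényi graphs. arXiv:2609.15566.

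Huang, J., McKenzie, T. and Yau, H.-T. (2024). Ramanujan property and edge universality of random regular graphs. arXiv:2412.20263.

Johnstone, I. M. (2008). Multivariate analysis and Jacobi ensembles: Largest eigenvalue, Tracy–Widom limits and rates of convergence. *Ann. Statist.* **36** 2638–2716.

Lee, J. O. and Schnelli, K. (2015). Edge universality for deformed Wigner matrices. *Rev. Math. Phys.* **27**.

Marcus, A. W., Spielman, D. A. and Srivastava, N. (2015). Interlacing families I: Bipartite Ramanujan graphs of all degrees. *Ann. of Math.* **182**.

Miller, S. J., Novikoff, T. and Sabelli, A. (2008). The distribution of the largest nontrivial eigenvalues in families of random regular graphs. *Experiment. Math.* **17**.

OpenAI (2026). GOE bulk universality for fixed-degree random regular graphs. Preprint, github.com/openai/math.

Tracy, C. A. and Widom, H. (1996). On orthogonal and symplectic matrix ensembles. *Comm. Math. Phys.* **177**.

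von Soosten, P. and Warzel, S. (2019). Random characteristics for Wigner matrices. *Electron. Commun. Probab.* **24**.

Wormald, N. C. (1999). Models of random regular graphs. In *Surveys in Combinatorics*. Cambridge Univ. Press.

Yang, F. (2022). Sample canonical correlation coefficients of high-dimensional random vectors: Local law and Tracy–Widom limit. *Random Matrices Theory Appl.* **11** 2250007.
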